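# SCALING EXPONENTS OF PASSIVE ADVECTION IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The intermittency of a turbulent field shows most clearly in its structure functions of high order, which are controlled by rare events. These are also the quantities that perturbation theory fails to reach. Kraichnan's model [1] of a scalar advected by a Gaussian velocity is a case in point. The zero-mode analysis reviewed in [2] gives its exponents $\zeta_N$ as long as the anomaly is a small correction. In a high space dimension $d$ this requires $N\ll d$.

We shall determine the exponents to leading order in $d$, for every roughness of the velocity and for all orders $N$ that are not exponentially large in $d$. They follow a parabola up to its top, reached at $N$ proportional to $d$, and keep the top value afterwards. Balkovsky and Lebedev [3] predicted this behavior from a saddle-point approximation. We shall prove it by matching upper and lower bounds, with the limit of short distances taken before that of large $d$.

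## 2. Kraichnan model

The scalar obeys the equation

$$\partial_t\theta+v\cdot\nabla\theta=f \tag{1}$$

in $\mathbb R^d$, $d\ge3$. The velocity $v$ and the source $f$ are independent centered Gaussian fields, white in time. The source has spatial covariance $\mathcal C(x-x')$, where $\mathcal C$ is a rotation-invariant Schwartz function with $\int\mathcal C>0$. The velocity has homogeneous increments, and the increment across $x$ has covariance $2D(x)$, with

$$D(x)=\frac{|x|^\xi}{d}\Big[I+\frac{\xi}{d-1}\Big(I-\frac{x\otimes x}{|x|^2}\Big)\Big]. \tag{2}$$

This is the model of [2] in suitable units. We fix $0<\xi<2$ and put $\gamma=2-\xi$. Constants $C,c$ do not depend on $d$. Constants $C_d,c_d$ may depend on $d$, $N$ and $\mathcal C$. We write $\|\cdot\|_p$ for the $L^p$ norm over all the randomness.

It will be convenient to decompose the velocity into shells. Let

$$k_\lambda(x)=e^{-\lambda|x|^2}\Big[I-\frac{2\lambda}{d-1}\big(|x|^2I-x\otimes x\big)\Big],\qquad \mu(d\lambda)=\frac{\xi\,\lambda^{-1-\xi/2}}{2\Gamma(\gamma/2)}\,d\lambda . \tag{3}$$

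The kernel $k_\lambda$ is a positive multiple of $(\nabla\otimes\nabla-I\nabla^2)e^{-\lambda|x|^2}$, so it is the covariance of an incompressible field. Since $\int(1-e^{-\lambda u})\mu(d\lambda)=u^{\xi/2}$, we have $D=d^{-1}\int(I-k_\lambda)\mu(d\lambda)$. Also,

$$0\le I-k_\lambda(x)\le C\lambda|x|^2 I,\qquad \|k_\lambda(x)\|\le e^{-\lambda|x|^2/2}. \tag{4}$$

The $j$-th derivatives along unit vectors of $k_\lambda$, and of $d\cdot(k_\lambda-e^{-\lambda|x|^2}I)$, have operator norm at most $C_j\lambda^{j/2}$. The latter kernel vanishes to second order at the origin. Thus $k_\lambda$ is scalar up to corrections of order $1/d$.

We realize $v$ as a superposition of independent shells with covariances $d^{-1}k_\lambda\,\mu(d\lambda)$. For $\lambda$ below a threshold $\lambda_0>0$, we subtract from each shell its value at the origin. This makes the superposition converge and has no effect on relative motions. The threshold is always taken below the cutoffs in use.

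Let $\Lambda$ be a cutoff, possibly time dependent, and let $v^\Lambda$ be the smooth field made of the shells $\lambda\le\Lambda$. We replace the other shells by their eddy diffusivity. With time counted backwards from the moment of observation, a *$\Lambda$-trajectory* solves the Itô equation

$$dX=v^\Lambda(dt,X)+(\kappa/d)^{1/2}d\beta,\qquad \kappa=\mu\big((\Lambda,\infty)\big)=c\,\Lambda^{-\xi/2}. \tag{5}$$

This equation generates a smooth flow [4]. Different trajectories share $v$ and have independent Brownian motions $\beta$. We denote by $\langle\cdot\rangle$ the average over the $\beta$'s alone and set

$$K^\Lambda_{s,t}\psi(x)=\langle\psi(X_t)\rangle\quad\text{for } X_s=x .$$

The probability measure $K^\Lambda_{s,t}(x,\cdot)$ is the *cloud* issued from $x$.

The law of the relative motions is covariant under Euclidean motions and under the rescaling $x\to\rho x$, $t\to\rho^\gamma t$, $\Lambda\to\rho^{-2}\Lambda$. The squared distance $u$ of two trajectories has the drift

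$$U(u)=2\kappa+2\int_0^\Lambda\Big[1-e^{-\lambda u}\Big(1-\frac{2\lambda u}{d}\Big)\Big]\mu(d\lambda)\ \ge\ 2u^{\xi/2}. \tag{6}$$

The natural size of a cloud of age $t$ is therefore $R(t)=(\gamma t)^{1/\gamma}$.

Two cutoffs $\bar\Lambda\le\Lambda$ may be compared as follows. Along a $\Lambda$-trajectory, put

$$(\bar\kappa/d)^{1/2}d\bar\beta=(v^\Lambda-v^{\bar\Lambda})(d\tau,X)+(\kappa/d)^{1/2}d\beta .$$

By Lévy's characterization, $\bar\beta$ is a Brownian motion independent of $v^{\bar\Lambda}$. Hence $X$ is also a $\bar\Lambda$-trajectory, and $K^{\bar\Lambda}$ is the conditional expectation of $K^\Lambda$ given $v^{\bar\Lambda}$. The Clark–Ocone formula [5], applied at fixed $v^{\bar\Lambda}$, gives

$$\psi(X_t)-\bar\psi_s(X_s)=\int_s^t(\bar\kappa/d)^{1/2}\,\nabla\bar\psi_\tau(X_\tau)\cdot d\bar\beta_\tau,\qquad \bar\psi_\tau=K^{\bar\Lambda}_{\tau,t}\psi . \tag{7}$$

We shall use three elementary estimates. First, let $Y$ be a continuous martingale in $\mathbb R^d$ with covariance rate at most $(\Sigma/d)I$. Itô's formula for $|Y|^p$ and Hölder's inequality give, for $p\ge2$,

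$$\frac{d}{dt}\|Y\|_p^2\le\Big(1+\frac pd\Big)\|\Sigma\|_{p/2}. \tag{8}$$

For a real martingale with variance rate $\Sigma$, the right-hand side is replaced by $p\|\Sigma\|_{p/2}$.

Second, let two trajectories start within distance $R$ and run for a time at most $R^\gamma/\gamma$, with $\Lambda\ge R^{-2}$. Their difference satisfies (8) with $\Sigma=C(|X-X'|^\xi+R^\xi)$, whence

$$\|X-X'\|_p\le CR, \tag{9}$$

with $C$ depending only on $\xi$ and on an upper bound for $p/d$.

Third, the unit sphere has a $\frac12$-net of at most $5^d$ points. For a random linear map $T$ defined on $\mathbb R^d$, it follows that

$$\big\|\,\|T\|_{\rm op}\big\|_p\le2\cdot5^{d/p}\sup_{|\eta|=1}\|T\eta\|_p . \tag{10}$$

The prefactor stays bounded when $p$ is proportional to $d$.

## 3. Steady state

For a constant cutoff, the stationary scalar is

$$\theta^\Lambda(x)=\int_0^\infty K^\Lambda_{0,t}f(dt,\cdot)(x). \tag{11}$$

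Given $v$, it is Gaussian with variance $\int\langle\mathcal C(X_t-X'_t)\rangle dt$, where both trajectories start at $x$. On radial functions, the generator of $X-X'$ is $r^{1-d}\partial_r r^{d-1}a(r)\partial_r$ with $a(r)\ge r^\xi/d$. For any initial separation, therefore,

$$\mathbb E\int_0^\infty|\mathcal C(X_t-X'_t)|\,dt\le C_d:=d\int_0^\infty r^{1-d-\xi}\int_0^r|\mathcal C(\rho)|\rho^{d-1}d\rho\,dr<\infty .$$

By the Markov property, the $n$-th moment of this time integral is at most $n!\,C_d^n$. All moments of $\theta^\Lambda(x)$ are thus bounded uniformly in $\Lambda$ and $x$. The radial equation also shows that the two-point function is continuous, so that $\theta^\Lambda$ is continuous in every $L^p$.

By Section 2, $\theta^\Lambda(x)$ is a martingale in $\Lambda$. It converges in every $L^p$ to a limit $\theta(x)$. This is the steady state at zero diffusivity, understood in the usual sense of Le Jan and Raimond [6]. Its correlators are invariant under Euclidean motions.

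For real $N\ge2$ and $r=|x-x'|$, put

$$S_N(r)=\mathbb E|\theta(x)-\theta(x')|^N,\qquad \zeta_N^-=\liminf_{r\to0}\frac{\log S_N(r)}{\log r},\qquad \zeta_N^+=\limsup_{r\to0}\frac{\log S_N(r)}{\log r}. \tag{12}$$

The structure functions of $\theta^\Lambda$ increase to $S_N$ as $\Lambda\to\infty$. By Hölder's inequality, $\zeta^\pm_N/N$ does not increase with $N$. Since $\theta$ has all moments, the same inequality gives $S_N\le C_{d,\epsilon}S_{N'}^{1-\epsilon}$ for $N>N'$ and any $\epsilon\in(0,1)$. Hence $\zeta_N^-$ does not decrease with $N$.

## 4. Exponents of high order

The zero-mode mechanism was found in [7, 8, 9]. For fixed $N$, the perturbative calculations of [10, 11] give the main formula of [2], whose large-$d$ form is

$$\zeta_N=\frac{\gamma N}{2}-\frac{\xi N(N-2)}{2d}+O(d^{-2}). \tag{13}$$

They say nothing about $N$ comparable to $d$, where the two terms have the same size. Chertkov [12] argued from an instanton calculation that $\zeta_N$ becomes independent of $N$. Balkovsky and Lebedev [3] reduced a path integral over Lagrangian separations to two collective variables and arrived at $\zeta_N\approx d\,\varphi(N/d)$, where

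$$\varphi(\nu)=\begin{cases}\dfrac{\gamma\nu}{2}-\dfrac{\xi\nu^2}{2}, & \nu\le\nu_c:=\dfrac{\gamma}{2\xi},\\[2mm] \dfrac{\gamma^2}{8\xi}, & \nu\ge\nu_c .\end{cases} \tag{14}$$

Simulations in low dimensions support saturation [13], while a different approximation suggests logarithmic growth for $d=2$ [14].

The rigorous literature known to us does not reach (14). For the unforced model, Drivas, Galeati and Pappalettera [15] proved the sharp second-order regularity and, by interpolation, a bound corresponding to $\zeta_N\ge\gamma$. Bagnara and Pappalettera [16] showed that this bound is optimal over rough initial data, a result which does not concern the steady state. Armstrong and Zahedi [17] established anomalous exponents for a time-independent flow with a small Hurst exponent, at orders where the anomaly is still a small correction.

**Theorem.** *Fix $0<\xi<2$. If $N=N(d)\ge2$ is real and $\log N=o(d)$, then*

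$$\lim_{d\to\infty}\frac{\zeta_N^-}{d\,\varphi(N/d)}=\lim_{d\to\infty}\frac{\zeta_N^+}{d\,\varphi(N/d)}=1 . \tag{15}$$

The Theorem follows from two bounds. The first is proved in Sections 5–7 and the second in Section 8.

**Proposition 1.** *If $N$ is even and $N/d\to\nu\in(0,\nu_c]$, then*

$$\liminf_{d\to\infty}\ \zeta_N^-/N\ \ge\ (\gamma-\xi\nu)/2 .$$

**Proposition 2.** *Fix $\epsilon>0$ and a number $\sigma$ which either lies in $[0,\gamma/2)$ or exceeds $\gamma/2$ by a sufficiently small amount. For large $d$ and all real $N\ge2$,*

$$\zeta_N^+\le N\rho+(1+\epsilon)\frac{N}{N-1}\,\frac{\sigma^2d}{2\xi},\qquad \rho=\begin{cases}\gamma/2-\sigma+\epsilon,&\sigma<\gamma/2,\\ e^{-cd},&\sigma>\gamma/2,\end{cases} \tag{16}$$

*where $c=c(\xi,\sigma)>0$.*

To deduce (15), pass to a subsequence along which $N/d\to\nu\in[0,\infty]$.

- If $\nu<\nu_c$, take $\sigma=\xi\nu$ in (16). For the opposite bound, apply Proposition 1 with $\nu'\downarrow\nu$ and use the monotonicity of $\zeta_N^-/N$.
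- If $\nu\ge\nu_c$, let $\sigma\downarrow\gamma/2$ in (16), noting that $Ne^{-cd}\to0$. For the opposite bound, apply Proposition 1 with $\nu'\uparrow\nu_c$ and use the monotonicity of $\zeta_N^-$.

The Theorem also determines the probability of large increments $\delta\theta=\theta(x)-\theta(x')$. For $0<h<\gamma/2$, the upper and the lower limit of $\log\mathbb P(|\delta\theta|\ge r^h)/\log r$ as $r\to0$ both equal

$$d\,\Big[\frac{(\gamma/2-h)^2}{2\xi}+o(1)\Big]. \tag{17}$$

One inequality is Chebyshev's, with $N=\nu d$ and $\varphi'(\nu)=h$. For the other, take $\varphi'(\nu)=h-\epsilon$. The moments of orders $(\nu\pm\delta)d$, with $\delta$ small, show that for large $d$ the increments outside $[r^h,r^{h-2\epsilon}]$ contribute a vanishing fraction of $S_N(r)$. Thus $\mathbb P(|\delta\theta|\ge r^h)\ge\frac12S_N(r)\,r^{-N(h-2\epsilon)}$ for small $r$, and we let $\epsilon\to0$.

The picture guiding the proofs is the two-cloud picture of [3]. Clouds issued from nearby points both grow like $R(t)$, while the vector joining their centers is stretched by the strain at that scale. We have to show that no other behavior of the clouds dominates the $N$-th moment, however many scales are traversed.

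## 5. Spreading of trajectories

We first show that a cloud does not concentrate. The exceptional probability will be of order $e^{-cd^2}$, which moments of order $N\sim d$ do not see.

**Lemma 1.** *There is $c_0=c_0(\xi)>0$ with the following property. Let $d$ be large, $\Lambda$ constant, $x\in\mathbb R^d$ and $t_1>0$. With probability at least $1-e^{-d^2/40}$, for all $t\ge t_1$ the cloud $K^\Lambda_{0,t}(x,\cdot)$ gives mass at most $e^{-d/16}$ to every open ball of radius $c_0R(t_1)$.*

*Proof.* Put $n=\lfloor d/4\rfloor$ and $p=d/8$. Take trajectories $X_0,\dots,X_n$ issued from $x$. Let $G$ be the Gram matrix of the vectors $Z_i=X_i-X_0$, $1\le i\le n$, and let

$$V=(\det G)^{-p}.$$

Let $H_{ij}\,dt$ be the covariation of $Z_i$ and $Z_j$, summed over the $d$ components.

Each real Fourier mode of the velocity produces a displacement $Z_i\to Z_i+c_iy$. Here the $c_i$ are real numbers depending on the configuration, and $y$ is a Brownian increment in a hyperplane. The Brownian motions $\beta$ fit the same description, since the Laplacian is a multiple of the average of the Laplacians in hyperplanes. The generator therefore has the form

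$$\mathcal L=\tfrac12\int\mathrm{tr}(\Pi\nabla_y^2)\big|_{y=0}\,\varrho(dc,d\Pi),\qquad H=(d-1)\int c\otimes c\ \varrho(dc,d\Pi),$$

with $\varrho\ge0$ and $\Pi$ an orthogonal projection of rank $d-1$.

Recombine the $Z_i$ linearly so that $c$ becomes $(1,0,\dots,0)$. This shows that $\det G$, as a function of $y$, is proportional to the squared distance from $y$ to an affine subspace of dimension $n-1$. At $y=0$ this squared distance equals $1/(c\cdot G^{-1}c)$. Consequently

$$\nabla_y^2V=2pV\,(c\cdot G^{-1}c)\,\big[(2p+2)\,\eta\otimes\eta-\Pi'\big],$$

where $\eta$ is a unit vector and $\Pi'$ is an orthogonal projection of rank $d-n+1$. We have $\mathrm{tr}\,\Pi\Pi'\ge d-n$, and $d-n-2p-2\ge(d-1)/3$ for $d\ge10$. Hence

$$\mathcal LV\le-\frac p3\,V\,\mathrm{tr}(G^{-1}H)\le-\frac{pn}3\,V\Big(\frac{\det H}{\det G}\Big)^{1/n}. \tag{18}$$

We bound $\det H$ by successive conditioning, as in the theory of local nondeterminism [18]. At fixed positions, $H$ is the covariance matrix of the variables $Y_i-Y_0$, where $Y_i=b(X_i)+\kappa^{1/2}g_i$. The $g_i$ are independent standard normal variables, and $b$ is an independent scalar Gaussian field with

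$$\mathbb E\,(b(y)-b(y'))^2=U(|y-y'|^2)-2\kappa .$$

Let $h_i$ be the distance from $X_i$ to the affine span of $X_0,\dots,X_{i-1}$, so that $\det G=\prod h_i^2$. Choose a hyperplane containing that span, at distance $h_i$ from $X_i$, and let $X_i^*$ be the mirror image of $X_i$.

By reflection symmetry, the variable

$$\tfrac12\big(b(X_i)-b(X_i^*)\big)+\kappa^{1/2}g_i$$

is independent of the $Y_j-Y_0$ with $j<i$ and of the remaining part of $Y_i-Y_0$. By (6), its variance is at least $U(4h_i^2)/4\ge h_i^\xi/2$. This bounds from below the conditional variance of $Y_i-Y_0$ given its predecessors. Thus $\det H\ge2^{-n}(\det G)^{\xi/2}$, and (18) becomes

$$\mathcal LV\le-\frac{pn}{6}\,V^{1+\gamma/(2pn)} .$$

Since $\kappa>0$, we have $\det G>0$ almost surely at each positive time. Start from such a time. Then $V$ is a positive supermartingale. By Jensen's inequality, $(\mathbb EV)^{-\gamma/(2pn)}$ grows at rate at least $\gamma/12$. Sending the starting time to zero, we obtain

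$$\mathbb EV_t\le\big(12^{1/\gamma}/R(t)\big)^{2pn}.$$

The average $\langle V_t\rangle$ is also a supermartingale. Suppose that a ball of radius $c_0R(t_1)$ has mass above $e^{-d/16}$ at time $t$. Hadamard's inequality then gives

$$\langle V_t\rangle\ge e^{-d(n+1)/16}\,\big(2c_0R(t_1)\big)^{-2pn}.$$

It is enough to consider rational $t$, because the cloud is weakly continuous in time. Choose $c_0$ so that $2c_0\,12^{1/\gamma}=e^{-1}$. The maximal inequality bounds the probability in question by $e^{d(n+1)/16-dn/4}\le e^{-d^2/40}$. ∎

## 6. Averaged stretching

In this section and the next, $N$ is even and $N/d\to\nu\in(0,\nu_c]$. Constants may depend on $\nu$. We set

$$A=(\log d)^{1+\xi/2},\qquad B=e^{(\log\log d)^2},\qquad \bar\Lambda(t)=\frac{A}{R(t)^2},\qquad \alpha=\frac\xi2\Big(1+\frac Nd\Big),$$

and write $\bar K$ for $K^{\bar\Lambda}$. This cutoff keeps only the eddies that are not much smaller than the cloud. The parameters are chosen so that

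$$A\gg\log d,\qquad \log B\gg\log A,\qquad A^{\gamma/2}\log B=o(\log d). \tag{19}$$

We call a smooth random field $\psi$ *admissible* if the following three conditions hold:

- The field and each of its derivatives have all moments bounded uniformly in $x$.
- Its $N$-point function is invariant under Euclidean motions.
- It is independent of the velocity on the time interval under consideration.

Since $N$ is even, the $L^N$ norms of linear functionals of $\psi$ are then invariant too, and $\ell(\psi)=\|\nabla\psi(x)\|_N$ does not depend on $x$. The field $\bar K_{s,t}\psi$ is admissible for the times before $s$.

**Lemma 2.** *Let $R(t)=BR(s)$, let $d$ be large, and let $\psi$ be admissible. Then*

$$\ell(\bar K_{s,t}\psi)\le A^CB^{\alpha}\,\ell(\psi). \tag{20}$$

*If $\|\psi(x)-\psi(x')\|_N\le1+|x-x'|/R(t)$ for all $x,x'$, then also*

$$\ell(\bar K_{s,t}\psi)\le d/R(t). \tag{21}$$

*Proof.* By scaling we may take $R(s)=1$. Throughout the proof, $v$, $\kappa$ and $U$ refer to the cutoff $\bar\Lambda$. We write $Y\prec d^{-j}$ if $\|Y\|_{pd}\le d^{-j+o(1)}$ for each fixed $p>0$, uniformly over the times in $[s,t]$. Such bounds may be multiplied, averaged over $\beta$ and integrated over $[s,t]$. Let

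$$w(u)=\int_0^{\bar\Lambda}2\lambda e^{-\lambda u}\mu(d\lambda)\le\min\big(w(0),\ \xi u^{-\gamma/2}\big),\qquad w(0)=CA^{\gamma/2}R^{-\gamma}.$$

We have $|U'|\le Cw(0)$. By (19), $\exp\big(C\int_s^tw(0)\,d\tau\big)=d^{o(1)}$.

Let $X$ start at $x$, and let $e$ be the tangent vector solving $de=(e\cdot\nabla)v(d\tau,X)$, with $e_s$ a fixed unit vector. Then

$$e_s\cdot\nabla\bar K_{s,t}\psi(x)=\langle e_t\cdot\nabla\psi(X_t)\rangle . \tag{22}$$

Individual tangent vectors are stretched by all the retained eddies, too fast for (20). We shall show that only their mean contributes to (22).

*Step 1: crude bounds.* Let $\Phi_{\tau,t'}$ be the flow of (5). Its first derivatives $J,J'$ along two fixed unit vectors obey (8), with $\Sigma=Cw(0)|J|^2$ and likewise for $J'$. The mixed second derivative $J''$ obeys (8) with

$$\Sigma=Cw(0)\big(|J''|^2+\bar\Lambda|J|^2|J'|^2\big).$$

Gronwall's lemma gives $J,J',J''\prec1$. In particular $e\prec1$. The flow $\Phi_{\tau,t'}$ is independent of $(X_\tau,e_\tau)$, so (10) yields

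$$\|\nabla\Phi_{\tau,t'}(X_\tau)\|_{\rm op}\prec1,\qquad \|\nabla^2\Phi_{\tau,t'}(X_\tau)[e_\tau,\cdot\,]\|_{\rm op}\prec1 . \tag{23}$$

For two trajectories issued from $x$, (9) gives $\Delta:=X-X'\prec1$.

We can already prove (21), by the argument behind the Bismut–Elworthy–Li formula [19]. For every $\tau\in[s,t]$, the quantity (22) equals $\langle e_\tau\cdot\nabla\bar\psi_\tau(X_\tau)\rangle$. Average over $\tau$, and use the Cauchy–Schwarz inequality and (7). The square of (22) is at most

$$\frac{1}{(t-s)^2}\ \big\langle(\psi(X_t)-\psi(X_t'))^2\big\rangle\int_s^t\frac{d}{\kappa}\,\langle|e_\tau|^2\rangle\,d\tau .$$

Taking the $L^N$ norm first over $\psi$ and then over $v$, we bound (22) by $d^{1/2+o(1)}$. Together with (10), this gives (21).

*Step 2: concentration within the cloud.* Put

$$m=\langle e\rangle,\quad g=e-m,\quad z=X-\langle X\rangle,\quad u=|\Delta|^2,\quad a=\langle|z|^2\rangle,\quad b=\langle z\cdot g\rangle .$$

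Primes refer to the second trajectory. All these quantities are $\prec1$.

The Malliavin derivative of $(X_{t'},e_{t'})$ with respect to $\beta_\tau$ is $(\kappa/d)^{1/2}$ times the pair of matrices in (23). The Gaussian Poincaré inequality [5], applied at fixed $v$, therefore shows that a polynomial $F(X,e,X',e')$ with gradient $\prec1$ satisfies $\langle(F-\langle F\rangle)^2\rangle\prec1/d$. Its coefficients may depend on $v$. In particular,

$$\big\langle(u-2a)^2+(|z|^2-a)^2+(z\cdot g-b)^2+(e\cdot\Delta-b)^2+(z\cdot z')^2+(z\cdot g')^2+(g\cdot g')^2\big\rangle\prec\frac1d . \tag{24}$$

*Step 3: collective variables.* We have $2a=\langle u\rangle$ and $2b=\langle\Delta\cdot(e-e')\rangle$. Itô's formula gives

$$d(2a)=\langle U(u)\rangle\,d\tau+4\,\langle z\cdot v(d\tau,X)\rangle,$$

$$d(2b)=\langle U'(u)\,\Delta\cdot(e-e')\rangle\,d\tau+2\,\big\langle g\cdot v(d\tau,X)+z\cdot(e\cdot\nabla)v(d\tau,X)\big\rangle .$$

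Let $k=\int_0^{\bar\Lambda}(k_\lambda-I)\mu(d\lambda)$. Since $\langle z\rangle=\langle g\rangle=0$, the three elementary martingales above have the variance rates

$$d^{-1}\langle z\cdot k(\Delta)z'\rangle,\qquad d^{-1}\langle g\cdot k(\Delta)g'\rangle,\qquad -d^{-1}\langle z\cdot(e\cdot\nabla)(e'\cdot\nabla)k(\Delta)\,z'\rangle .$$

The matrices in these expressions are $\prec1$, and they are scalar up to errors $\prec1/d$. By (24), the rates are $\prec d^{-3/2}$. By the scalar version of (8), the martingales are $\prec d^{-1/4}$.

Again by (24), the first drift equals $U(2a)$ and the second is bounded by $Cw(0)|b|$, up to errors $\prec d^{-1/2}$. Let $\bar u$ solve $d\bar u/d\tau=U(\bar u)$ with $\bar u(s)=0$. Gronwall's lemma gives

$$2a-\bar u\prec d^{-1/4},\qquad b\prec d^{-1/4}. \tag{25}$$

By (6), $\bar u^{\gamma/2}\ge\gamma(\tau-s)$. Splitting the time integral at $\gamma(\tau-s)=A^{-\gamma/2}$, we find

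$$\int_s^tw(\bar u)\,d\tau\le C+\frac\xi2\log A+\xi\log B . \tag{26}$$

The mean $m$ is a martingale with covariance rate

$$-\frac1d\big\langle(e\cdot\nabla)(e'\cdot\nabla)k(\Delta)\big\rangle=\frac1d\Big[\big\langle w(u)\,e\cdot e'+2w'(u)(e\cdot\Delta)(e'\cdot\Delta)\big\rangle I+E\Big],$$

where $\|E\|_{\rm op}\prec1/d$. By (24) and (25), inequality (8) applies with $\Sigma=w(\bar u)|m|^2+E'$, where $0\le E'\prec d^{-1/4}$. Using (26), we obtain

$$\|m_t\|_N\le A^CB^\alpha . \tag{27}$$

*Step 4: the fluctuating part.* We now work at time $t$ and fix $v$. Let $\|\cdot\|_*$ denote the $L^N$ norm over $\psi$ alone. We claim that

$$\big\|\langle g\cdot\nabla\psi(X)\rangle\big\|_*\le Y\,\ell(\psi),\qquad Y\prec d^{-1/16}, \tag{28}$$

where $Y$ depends only on $v$.

Take $n=\lceil d^{1/4}\rceil$ independent samples $(X_i,g_i)$ from the cloud. Let $\Pi$ be the orthogonal projection onto the span of the $z_i$, and put $g_i^\perp=g_i-\Pi g_i$. By exchangeability and Minkowski's inequality,

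$$\big\|\langle g\cdot\nabla\psi(X)\rangle\big\|_*\le\ell(\psi)\,\langle|\Pi g_1|\rangle+\Big\langle\Big\|\frac1n\sum_ig_i^\perp\cdot\nabla\psi(X_i)\Big\|_*\Big\rangle . \tag{29}$$

Let $\delta$ be the Hilbert–Schmidt distance from the Gram matrix of the $z_i$ to $(\bar u/2)I$. By (24) and (25),

$$\langle\delta^2\rangle\prec nd^{-1/2}+n^2/d\prec d^{-1/4}.$$

At time $t$ we have $\bar u\ge4$, so the Gram matrix is at least $I$ whenever $\delta\le1$. Thus, in all cases,

$$|\Pi g_1|\le\Big(\sum_j(z_j\cdot g_1)^2\Big)^{1/2}+\delta\,|g_1| .$$

Using (24) and (25) once more, we get $\langle|\Pi g_1|\rangle\prec d^{-1/8}$.

For the second term of (29), fix the sample. Rotations about $\langle X\rangle$ that act only on the orthogonal complement of the $z_i$ leave all the $X_i$ in place. By the invariance of the $N$-point function of $\psi$, the norm does not change if all the $g_i^\perp$ are replaced by $Og_i^\perp$, with $O$ such a rotation. We may therefore average its $N$-th power over $O$.

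We use the concentration of Haar measure on $SO(j)$: a centered function that is $L$-Lipschitz for the Hilbert–Schmidt metric has $L^N$ norm at most $CL(N/j)^{1/2}$ [20, Ch. 5]. Here $j\ge d-n$ and the function is linear in $O$, with

$$L\le\frac1n\Big(\sum_{i,i'}(g_i\cdot g_{i'})^2\Big)^{1/4}\Big(\sum_i|\nabla\psi(X_i)|^2\Big)^{1/2}.$$

Indeed, the first bracket, raised to the power $1/4$, bounds the operator norm of the matrix with columns $g_i^\perp$. Its average is $\prec n+n^2/d\prec n$ by (24). The last factor has $\|\cdot\|_*$ norm at most $n^{1/2}\ell(\psi)$. The second term of (29) is therefore at most $\ell(\psi)$ times a quantity $\prec n^{-1/4}$. This proves (28).

Finally, substitute $e_t=m_t+g_t$ in (22). Since $\psi$ is independent of $v$, the $L^N$ norm of (22) is at most $(\|m_t\|_N+o(1))\,\ell(\psi)$. Inequalities (27) and (10) give (20). ∎

## 7. Passage through the scales

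We now restore the small eddies and iterate, following the pattern of the large-scale regularity arguments of homogenization theory [21]. Let $\varepsilon=B^{-J}$, where $J=\lceil(\log d)^{1+\xi/4}/\log B\rceil$. Then

$$\log d\ll\log(1/\varepsilon)\ll A. \tag{30}$$

**Lemma 3.** *Let $R(t)=1$ and let $\Lambda\ge A/\varepsilon^2$ be constant. Let $\psi$ be admissible, with $\|\psi(y)-\psi(y')\|_N\le1+|y-y'|$ for all $y,y'$. For $|x-x'|=\varepsilon$,*

$$\|K^\Lambda_{0,t}\psi(x)-K^\Lambda_{0,t}\psi(x')\|_N\le\varepsilon^{1-\alpha-o(1)},$$

*where $o(1)\to0$ as $d\to\infty$, uniformly in $\Lambda$ and $\psi$.*

*Proof.* Define $s$ by $R(s)=\varepsilon$, and put $\bar\psi_\tau=\bar K_{\tau,t}\psi$. Apply (21) once and (20) $J-1$ times. By (19) and (30),

$$\ell(\bar\psi_s)\le d\,(A^CB^\alpha)^{J-1}\le\varepsilon^{-\alpha-o(1)} .$$

Let $X,X'$ be $\Lambda$-trajectories issued at time zero from $x,x'$. Their positions at time $s$ are independent of $\bar\psi_s$. Hence, by (9),

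$$\|\bar\psi_s(X_s)-\bar\psi_s(X'_s)\|_N\le C\varepsilon\,\ell(\bar\psi_s)\le\varepsilon^{1-\alpha-o(1)} .$$

It remains to show that $M=\psi(X_t)-\bar\psi_s(X_s)$ satisfies $\|\langle M\rangle\|_N\le\varepsilon$. The same bound will hold for $X'$.

Let $\bar X$ be a $\bar\Lambda$-trajectory issued from $X_s$ at time $s$, with a new Brownian motion. Averaging $\psi(X_t)-\psi(\bar X_t)$ over the latter gives $M$. Both $X$ and $\bar X$ are $\bar\Lambda$-trajectories on $[s,t]$, so (9) gives $\|X_t-\bar X_t\|_{2N}\le C$. Integrating first over $\psi$, we obtain

$$\|M\|_N\le C,\qquad \|\langle M\rangle 1_{\Omega}\|_N\le C\,\mathbb P(\Omega)^{1/(2N)} \tag{31}$$

for any event $\Omega$ determined by the velocity.

Call a time $\tau\in[s,t]$ *good* if $K^\Lambda_{0,\tau}(x,\cdot)$ gives mass at most $e^{-d/16}$ to every open ball of radius $c_0R(\tau)/2$. Let $\Omega$ be the event that some time is not good. Lemma 1, applied at dyadic values of $R(t_1)$, gives $\mathbb P(\Omega)\le e^{-d^2/50}$. By (31), $\Omega$ contributes at most $Ce^{-cd}$ to $\|\langle M\rangle\|_N$.

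Formula (7) represents $M$ as the final value of a martingale, in the filtration where $\psi$ and $v^{\bar\Lambda}$ are known from the start. Its variance rate is $(\bar\kappa/d)|\nabla\bar\psi_\tau(X_\tau)|^2$. Averaging over $\beta$ gives

$$\langle M\rangle=\int_s^t\big\langle\nabla\bar\psi_\tau(X_\tau)\cdot(v^\Lambda-v^{\bar\Lambda})(d\tau,X_\tau)\big\rangle .$$

The omitted shells have covariance $k^>/d$, where $k^>=\int_{\bar\Lambda}^\Lambda k_\lambda\,\mu(d\lambda)$. By (4), $\|k^>(y)\|\le\bar\kappa\,e^{-\bar\Lambda|y|^2/2}$. At a good time, therefore,

$$\sup_y\langle\|k^>(y-X_\tau)\|\rangle\le\delta\,\bar\kappa,\qquad \delta=e^{-d/16}+e^{-c_0^2A/8}.$$

Let $X''$ be a second trajectory issued from $x$. At a good time, the variance rate of $\langle M\rangle$ is

$$\frac1d\big\langle\nabla\bar\psi_\tau(X)\cdot k^>(X-X'')\nabla\bar\psi_\tau(X'')\big\rangle\le\frac1d\big\langle\|k^>(X-X'')\|\,|\nabla\bar\psi_\tau(X)|^2\big\rangle\le\delta\,\Big\langle\frac{\bar\kappa}{d}|\nabla\bar\psi_\tau(X)|^2\Big\rangle .$$

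Insert the indicator of good times into the integral for $\langle M\rangle$. This indicator is adapted, and the integral is unchanged outside $\Omega$. The resulting martingale has quadratic variation at most $\delta$ times the $\beta$-average of that of $M$.

The Burkholder–Davis–Gundy inequalities hold in $L^N$ in both directions with constants at most $CN$. Together with (31), they give

$$\|\langle M\rangle\|_N\le CN^2\delta^{1/2}+Ce^{-cd}.$$

By (30), this is at most $\varepsilon$ for large $d$. ∎

We may now prove Proposition 1. Put $\omega=S_N^{1/N}$, and let $\omega_\Lambda$ be the corresponding function for $\theta^\Lambda$. Two points at distance $r$ can be joined by at most $2+r/R$ steps of length exactly $R$. Hence

$$\omega_\Lambda(r)\le(2+r/R)\,\omega_\Lambda(R), \tag{32}$$

and the same holds for $\omega$.

For $R\le1$ and $t=R^\gamma/\gamma$, split the integral (11) at time $t$:

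$$\theta^\Lambda=K^\Lambda_{0,t}\tilde\theta+\int_0^tK^\Lambda_{0,\tau}f(d\tau,\cdot).$$

The field $\tilde\theta$ has the correlators of $\theta^\Lambda$ and is independent of the velocity on $[0,t]$. Its radial mollifications are admissible, and they converge to it in $L^N$ uniformly in $x$. By (32), the rescaled Lemma 3 applies to these mollifications divided by $2\omega_\Lambda(R)$, provided $\Lambda\ge A/(\varepsilon R)^2$.

Given $v$, the increment of the source term between $x$ and $x'$ is Gaussian. By Jensen's inequality, its variance is at most

$$2\int_0^t\langle\mathcal C(0)-\mathcal C(X-X')\rangle\,d\tau\le C_d\int_0^t\langle|X-X'|^2\rangle\,d\tau .$$

For $|x-x'|=\varepsilon R$, its $L^N$ norm is thus at most $C_dR$, by (9). Letting $\Lambda\to\infty$, we arrive at

$$\omega(\varepsilon R)\le\varepsilon^{h}\,\omega(R)+C_dR\qquad(R\le1),$$

where $h=1-\alpha-o(1)<1$ does not depend on $R$.

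Iteration gives $\omega(\varepsilon^j)\le C_d\,\varepsilon^{jh}$ for all $j$. By (32), $\omega(r)\le C_dr^h$ for all $r\le1$. Since $1-\alpha\to(\gamma-\xi\nu)/2$, Proposition 1 follows. ∎

## 8. Fronts

To prove Proposition 2, we exhibit velocities that keep two clouds apart. We shall bias the strain along an axis carried by the flow. That the axis must be allowed to fluctuate was noted in [3].

Fix a small $r$. In this section we put $R(t)=(r^\gamma+\gamma t)^{1/\gamma}$ and take a constant cutoff $\Lambda\ge d/r^2$. Let $v^\chi$ be obtained by weighting the shells with

$$\chi_t(\lambda)=e^{-\lambda R^2/2}\,1_{\{\lambda\le d/R^2\}},$$

the spatially constant subtraction being the same as in $v^\Lambda$. Define a point $\hat X$ and a unit vector $\mathbf n=e/|e|$ by

$$d\hat X=v^\chi(dt,\hat X),\qquad de=(e\cdot\nabla)v^\chi(dt,\hat X).$$

Both are determined by the velocity.

Decompose $(\mathbf n\cdot\nabla)v^\chi(dt,\hat X)=\mathbf n\,dW+dW^\perp$ into its longitudinal and transverse parts. As for any isotropic Brownian flow [22], their covariances are read off from

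$$-(\mathbf n\cdot\nabla)^2k_\lambda(0)=2\lambda I+\frac{4\lambda}{d-1}(I-\mathbf n\otimes\mathbf n).$$

The two parts are uncorrelated. Their total variance rates are $w_\chi/d$ and $w_\chi(1+1/d)$ respectively, where

$$w_\chi=\int2\lambda\chi^2\mu(d\lambda)=(\xi+o(1))R^{-\gamma}.$$

It follows that

$$d\mathbf n=dW^\perp-\tfrac12w_\chi(1+1/d)\,\mathbf n\,dt .$$

We bias the law of the velocity by the Girsanov density $\mathcal G$ of the martingale $(\sigma d/\xi)W$, and denote the new law by $\mathbb P^\sigma$. The quadratic variation of $W$ is deterministic. Up to the time when $R=1$, therefore,

$$\|\mathcal G\|_{N/(N-1)}=\exp\Big[(1+o(1))\,\frac{\sigma^2d}{2\xi(N-1)}\,\log\frac1r\Big], \tag{33}$$

where $o(1)$ depends only on $d$ and $\xi$.

For a $\Lambda$-trajectory $X$, introduce the variables

$$Z=X-\hat X,\qquad y=\frac{\mathbf n\cdot Z}{R},\qquad q=\frac12+\frac{|Z|^2}{R^2},\qquad T=\log\frac Rr .$$

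The covariance rate of $Z$ is

$$\frac1d\int_0^\infty\big[(1+\chi^2)I-2\chi k_\lambda(Z)\big]\mu(d\lambda)=\frac{R^\xi}{d}\big[(2q^{\xi/2}-1)I+o(1)\big].$$

Its cross-covariance rate with $(\mathbf n\cdot\nabla)v^\chi(dt,\hat X)$ is

$$-\frac1d\int\chi\,(\mathbf n\cdot\nabla)k_\lambda(Z)\,\mu(d\lambda)=\frac{R^{1-\gamma}}{d}\big[(\xi q^{-\gamma/2}+o(1))\,y\,I+O(1/d)\big].$$

The errors are in operator norm, uniformly for bounded $q$.

The bias leaves the equation for $\mathbf n$ unchanged. It gives $Z$ a drift equal to $\sigma d/\xi$ times the last matrix applied to $\mathbf n$. By rotation and scale invariance, $(y,q)$ is a diffusion homogeneous in $T$, whose law does not depend on $r$ or $\Lambda$. Since $dT=R^{-\gamma}dt$, Itô's formula gives, under $\mathbb P^\sigma$,

$$\begin{aligned}dq&=\big[2q^{\xi/2}-2q+2\sigma y^2q^{-\gamma/2}+o(1)\big]\,dT+dM_q,\\ dy&=\Big[\Big((\xi+\sigma)q^{-\gamma/2}-1-\frac\xi2+o(1)\Big)y+O(1/d)\Big]\,dT+dM_y .\end{aligned} \tag{34}$$

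The martingales have variance rates $O(1/d)$. That of $M_y$ is

$$d^{-1}\big[2q^{\xi/2}-1+\xi(q-\tfrac12-y^2)+o(1)\big].$$

We claim that, for large $d$, there are a starting point and a number $y_0>0$, both independent of $r$, such that

$$\mathbb P^\sigma\big(y\ge y_0\ \text{and}\ q\le2\ \text{as long as}\ R\le1\big)\ge c_d\,r^{\rho}, \tag{35}$$

with $\rho$ as in (16).

Suppose first that $\sigma<\gamma/2$. Put $Y=d^{1/2}y$, and start in the set $\mathcal I=\{1\le Y\le2,\ |q-1|\le\delta\}$ with $\delta$ small. As $d\to\infty$, the coefficients of $(Y,q)$ converge locally uniformly. The process therefore converges in law on bounded time intervals, also along convergent sequences of starting points [23].

In the limit, $q$ solves $\dot q=2q^{\xi/2}-2q$ and moves monotonically towards $1$. The variable $Y$ becomes a Gaussian process with a linear restoring force, whose rate is within $C\delta$ of $\gamma/2-\sigma$. Its noise is bounded above and away from zero. If $\Theta(T)$ is the time integral of the rate, then $e^{\Theta}Y$ is a Brownian motion run with a clock comparable to $e^{2\Theta}$ for $T\ge1$.

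By the reflection principle, the limiting $Y$ stays positive up to a time $T_0\ge1$ and ends in $(1,2)$ with probability at least

$$c\,e^{-(\gamma/2-\sigma+C\delta)T_0},$$

where $c$ does not depend on $T_0$. Requiring $\delta'<Y<1/\delta'$ throughout costs at most a factor $2$ if $\delta'=\delta'(T_0)$ is small. Together with the conditions $|q-1|<2\delta$ throughout and $|q-1|<\delta$ at the end, this defines an open set of paths.

Choose $\delta$ small, then $T_0$ large, and then $d$ large. From every point of the compact set $\mathcal I$, the actual process satisfies these conditions, and so returns to $\mathcal I$, with probability at least $e^{-(\gamma/2-\sigma+\epsilon)T_0}$. The Markov property gives (35) with $y_0=\delta'd^{-1/2}$.

Suppose next that $\sigma$ is slightly above $\gamma/2$. The limiting drift in (34) then has a fixed point with $y_*>0$, given by

$$q_*^{\gamma/2}=\frac{\xi+\sigma}{1+\xi/2}>1,\qquad y_*^2=\frac{q_*(q_*^{\gamma/2}-1)}{\sigma}.$$

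For $\sigma$ close to $\gamma/2$, it lies in the region $y^2<q-\frac12$, $q<2$. In the variables $(q,y)$, the Jacobian there is

$$\begin{pmatrix}\xi q_*^{-\gamma/2}-2-\sigma\gamma y_*^2q_*^{-1-\gamma/2}&4\sigma y_*q_*^{-\gamma/2}\\ -\frac\gamma2(\xi+\sigma)\,y_*q_*^{-1-\gamma/2}&0\end{pmatrix}.$$

Its trace is negative and its determinant is positive, so the fixed point is linearly stable.

Let $\mathcal I$ be a small closed ellipse around it, defined by a quadratic Lyapunov function. The limiting flow maps $\mathcal I$ into its interior. Gronwall's lemma and the exponential martingale inequality show that, with probability at least $1-e^{-c'd}$, the process started in $\mathcal I$ stays in the doubled ellipse for a unit time and ends in $\mathcal I$. Iteration gives (35) with $\rho=e^{-cd}$.

It remains to convert (35) into a bound on $S_N$. Since $\int\mathcal C>0$, the Fourier transform $\hat{\mathcal C}$ is bounded below near the origin. Choose a real radial Schwartz function $F$, without zeros on $|Z|\le2$, whose Fourier transform has sufficiently small support. Then

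$$\Psi(Z,\mathbf n)=(\mathbf n\cdot Z)\,F(Z)^2$$

has its Fourier transform in $Z$ supported where $\hat{\mathcal C}\ge c_d$. For any finite signed measure $\pi$, and any $\hat X$ and $\mathbf n$, the Cauchy–Schwarz inequality gives

$$\Big|\int\Psi(\cdot-\hat X,\mathbf n)\,d\pi\Big|^2\le C_d\,\mathcal E(\pi),\qquad \mathcal E(\pi)=\iint\mathcal C(x_1-x_2)\,\pi(dx_1)\pi(dx_2). \tag{36}$$

Under $\mathbb P^\sigma$, the generator of the Markov process $(Z,\mathbf n)$ is invariant under simultaneous orthogonal transformations of both vectors, and also under $\mathbf n\to-\mathbf n$. The expectation of $\Psi$ at a later time is therefore an invariant function of the initial data, odd in $\mathbf n$. Such a function changes sign when $Z$ is reflected in the hyperplane $\mathbf n^\perp$. In particular, it vanishes when $y=0$.

By the strong Markov property, the paths that reach $y=0$ contribute nothing to the expectation. On all other paths $\Psi\ge0$. Hence (35) implies

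$$\mathbb E^\sigma\,\Psi(Z_t,\mathbf n_t)\ge c_d\,r^\rho\qquad\text{when }\tfrac12\le R(t)\le1 .$$

Let $x$ be the starting point of $X$, and let $x'$ be its mirror image in the hyperplane through $\hat X_0$ orthogonal to $\mathbf n_0$. Then $|x-x'|=c_dr$. For the trajectory issued from $x'$, the expectation of $\Psi$ has the opposite sign.

Put $\pi_t=K^\Lambda_{0,t}(x,\cdot)-K^\Lambda_{0,t}(x',\cdot)$ and $Q=\int_{1/2\le R\le1}\mathcal E(\pi_t)\,dt$. Since $\mathcal G$, $\hat X$ and $\mathbf n$ depend only on the velocity, (36) gives

$$c_d\,r^\rho\le\mathbb E^\sigma Q^{1/2}\le\|Q^{1/2}\|_N\,\|\mathcal G\|_{N/(N-1)} .$$

Given $v$, the increment $\theta^\Lambda(x)-\theta^\Lambda(x')$ is Gaussian with variance at least $Q$. Thus $S_N(|x-x'|)\ge\|Q^{1/2}\|_N^N$. Inserting (33) and letting $r\to0$, we obtain (16). This proves Proposition 2 and completes the proof of the Theorem. ∎

## 9. Conclusions

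We have determined the scaling exponents of the Kraichnan scalar in high dimensions, in a range where the anomaly is as large as the normal term. Below $N=d(2-\xi)/(2\xi)$, the moments are governed by the stretching of the mean tangent vector of a cloud, and they are lognormal to leading order. Above that value, the bound that is attained comes from a strain just strong enough to keep two clouds apart. Its cost, $d(2-\xi)^2/(8\xi)$ per logarithmic unit of scale, is the height of the plateau predicted in [3].

The result concerns the leading order in $d$. It does not resolve the $1/d$ correction in (13) at fixed $N$, and it does not assert that $\zeta_N^-=\zeta_N^+$ at finite $d$. Nor does it describe $N\to\infty$ at fixed $d$, since the term $Ne^{-cd}$ in (16), which measures the leakage between the two clouds, is then no longer negligible.
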